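# Limit shapes of the six-vertex model with rare corners of both signs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the six-vertex model near $\Delta=1$ when the corner weight $c$ tends to zero as the size $N$ grows. For $c$ of order $1/N$ we prove a variational principle on rectilinear domains. Its Euler–Lagrange equations form an integrable hyperbolic system, and its maximizer is unique when $\Delta\le1$. For domain wall boundary conditions we express the limit shape, on both sides of $\Delta=1$, through two explicit Fredholm determinants. When $1/N\ll c\ll1$ and $\Delta\le 1$, this limit shape becomes the copula of the uniform measure on an ellipse.

## 1. Introduction

A basic problem about the six-vertex model is to find the macroscopic shape of a random configuration in a large domain. The standard test case is the $N\times N$ square with domain wall boundary conditions (DWBC), whose configurations are the alternating sign matrices. The answer depends on the weights $a,b,c$. It changes its nature when $\Delta=(a^2+b^2-c^2)/(2ab)$ crosses $1$, the boundary between the disordered and ferroelectric phases.

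Gorin and Kenyon [GK] treated the limit $c=0$ with $b/a=1+O(1/N)$. Only corners of one sign survive there, and the model becomes a Mallows permutation with restricted positions. Its limit shape solves the Liouville equation, and is proved to be unique, under a smoothness hypothesis, when $N\log(b/a)$ is small. They leave open what happens for positive $c$.

In this paper $c$ is positive and tends to zero with $N$, so corners of both signs are present. We put $a=1$, $b=e^{-\beta/N}$ and $c=\gamma/N$. For fixed $\gamma,\beta$ we prove a variational principle on the domains of [GK]. Its maximizer is unique for all $|\beta|\le\gamma$, which is the limiting form of $\Delta\le1$ (Theorem 3.1). The Liouville equation is replaced by a hyperbolic system with a Lax pair (Theorem 3.6 and Proposition 3.7). For DWBC we prove uniqueness for all $\gamma>0$ and $\beta\in\mathbb R$, and compute the limit shape:
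$$\mathfrak h_{\gamma,\beta}(x,y)=\frac1{2\sqrt{\beta^2-\gamma^2}}\log\frac{\tau_{z_+}(x,y)}{\tau_{z_-}(x,y)} .$$
Here $\tau_{z_\pm}$ are Fredholm determinants with explicit kernels (Theorem 4.1).

When $\gamma$ grows with $N$, at any rate $o(N)$, a different variational principle holds, with an elementary surface tension (Theorem 3.2). For DWBC its solution is obtained from the uniform measure on an ellipse by making the marginals uniform (Theorem 5.1). Thus one formula describes the model from Mallows permutations, which have no frozen regions, to the disordered phase with its arctic curve (Corollary 5.3).

For fixed weights, limit shapes are known at the free-fermion point [CKP] and for the five-vertex model [GKW]. Lammers and Tassy [LT] proved a variational principle for $c\ge\max(a,b)$. Bufetov and Obukhov [BO] recently found the limit shape of uniform alternating sign matrices, and Bufetov [Bu] announced the DWBC limit shape for $\Delta<-1$ and $-1<\Delta\le1/2$. These results do not reach the neighborhood of $\Delta=1$. For $|\beta|>\gamma$ our scaling is the one in which Borodin and Gorin [BG] derived a linear telegraph equation for the stochastic model with free exit data. The case $c=0$ with DWBC goes back to [St, SW].

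We borrow several ideas. The general scheme of the variational principles is that of [CKP], and Step 3 in the proof of Theorem 3.6 extends the four-point variation of [GK]. Our hyperbolic system is a real form of Cherednik's anisotropic chiral field [Ch]. Classical limits of this kind are familiar in physics [FR, MPP]. Reducing a large deviation problem to a scalar factorization by inverse scattering follows [KLD, MMS, Ts], and solving characteristic problems by matrix factorization goes back to [Kr]. The proofs below do not depend on any of these papers.

We do not treat fixed weights. We also leave open uniqueness on general domains when $|\beta|>\gamma$, and explicit solutions on domains other than the square.

## 2. Problem setup

### 2.1. The model

Paths go up and to the right on the $N\times N$ grid. Give label $1$ to occupied vertical edges and to empty horizontal edges, and label $0$ to all others. The *inputs* of a vertex are its left and bottom labels. The six vertex types are as follows.

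- The inputs differ and both pass straight through. The weight is $a=1$.
- The inputs agree and both pass straight through. The weight is $b$.
- The inputs agree and both flip. The weight is $c$. This is a *positive corner* if the inputs are $0$, and a *negative corner* if they are $1$.

DWBC prescribe label $0$ on the left and bottom sides and label $1$ on the right and top sides. We identify vertices with the squares of side $1/N$ that tile $[0,1]^2$.

A *domain* $\Omega\subset[0,1]^2$ is a union of cells of a rectangular grid with rational coordinates, subject to two conditions. First, each row and each column of cells meets $\Omega$ in a non-empty interval. Second, there is a function $g_0$ with uniform marginals that is a positive constant on each cell of $\Omega$ and zero elsewhere. These are the convex non-degenerate domains of [GK].

We let $N$ run through multiples of the common denominator, and consider DWBC configurations with all corners in $\Omega$. Labels outside $\Omega$ are then deterministic. The weight of a configuration is the product of all $N^2$ vertex weights, and $Z_N$ is the total weight.

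### 2.2. Profiles

A *profile* $P=(n^+,n^-,s,t)$ consists of two finite non-negative measures $n^\pm$ on $[0,1]^2$ and two functions $s,t$ with values in $[0,1]$, such that
$$s_x=t_y=m:=n^+-n^-$$
as distributions in the open square. We identify a measure with its density when it has one, and write $|P|$ for the mass of $n^++n^-$. We use weak convergence for $n^\pm$ and weak-$*$ convergence for $s,t$. The sets $\{|P|\le K\}$ are then compact. Put
$$u=1-2s,\quad v=1-2t,\quad A^+=(1-s)(1-t),\quad A^-=st,$$
$$A=A^++A^-=\tfrac12(1+uv),\qquad G=\sqrt{A^+A^-}=\tfrac14\sqrt{(1-u^2)(1-v^2)}.$$

A profile is *admissible* if $n^\pm$ have densities vanishing off $\Omega$, $m$ has uniform marginals, $s=\int_0^xm$ and $t=\int_0^ym$. Its *height function* is $h=\int_0^x\!\int_0^y m$, so that $s=h_y$ and $t=h_x$. (The height function of [GK] is $y-h$.)

A configuration defines a profile $P_N$. Here $n^\pm=N$ on the squares of the positive, respectively negative, corners, while $s$ and $t$ interpolate linearly the horizontal and vertical labels. In our model $P_N$ is admissible, and we denote its height function by $h_N$. A limit of admissible profiles is admissible provided its measures have densities.

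Let $h_0$ be the height function for $n^+=g_0$, $n^-=0$. Its gradient lies in $(0,1)^2$ a.e. on $\Omega$, and is a constant in $\{0,1\}^2$ on each other cell. Let $\mathfrak H$ be the set of Lipschitz functions $h$ with $\nabla h\in[0,1]^2$, $h=\min(x,y)$ on the boundary of the square, and $\nabla h=\nabla h_0$ off $\Omega$. It is compact in the uniform topology and contains every $h_N$. For $h\in\mathfrak H$ we also write $s=h_y$, $t=h_x$.

## 3. Asymptotic theorems

### 3.1. Asymptotic regimes

Write $b=e^{-\beta_N/N}$ and $c=\gamma_N/N$. We consider two regimes as $N\to\infty$:

- **(C)** $\gamma_N\to\gamma\in(0,\infty)$ and $\beta_N\to\beta\in\mathbb R$.
- **(D)** $c\to0$, $\gamma_N\to\infty$ and $\beta_N/\gamma_N\to\kappa\in[-1,1]$.

The inequality $\Delta\le1$ is equivalent to $|1-b|\le c$. Hence any sequence of weights with $c\to0$, $\liminf Nc>0$ and $\Delta\le1$ has a subsequence in regime (D), or in regime (C) with $|\beta|\le\gamma$. The setting of [GK] is $\gamma=0$, with $r=2\beta$.

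### 3.2. Variational principles

Define the *energy* of a profile by
$$\mathcal E(P)=\iint\Big[\sum_\pm n^\pm\Big(1+\log\frac{\gamma A^\pm}{n^\pm}\Big)-\beta A\Big]\,dx\,dy, \tag{3.1}$$
and set $\mathcal E=-\infty$ unless both measures have densities. Define also
$$\Sigma_\kappa=2G-\kappa A,\qquad \mathcal S(h)=\iint\Sigma_\kappa\,dx\,dy. \tag{3.2}$$

**Theorem 3.1.** *In regime (C), $\mathcal E$ attains a maximum $\mathcal F$ on admissible profiles, and $N^{-1}\log Z_N\to\mathcal F$. The probability that $P_N$ lies outside a given neighborhood of the set of maximizers is exponentially small in $N$. If $|\beta|\le\gamma$, the maximizer is unique.*

Whenever the maximizer is unique, it follows that $h_N$ converges to its height function, uniformly and in probability.

**Theorem 3.2.** *In regime (D), $\mathcal S$ has a unique maximizer $\mathfrak h$ on $\mathfrak H$. We have $(cN^2)^{-1}\log Z_N\to\mathcal S(\mathfrak h)$, and $h_N\to\mathfrak h$ uniformly in probability.*

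The proofs occupy the rest of this section.

**Lemma 3.3.** *For an admissible profile,*
$$\mathcal E=\log\gamma-2+\iint\Big[n^+(1-\log n^+)+n^-\Big(1+\log\frac{\gamma^2G^2}{n^-}\Big)-\beta A\Big], \tag{3.3}$$
$$\mathcal E=\iint\Big[\sum_\pm n^\pm\Big(1+\log\frac{\gamma G}{n^\pm}\Big)-\beta A\Big]. \tag{3.4}$$
*For any profile with densities, $\mathcal E$ is at most the right side of (3.4) plus $2$.*

*Proof.* Let $\phi$ be one of $s,1-s,t,1-t$. The function $m\min(|\log\phi|,R)$ is an exact derivative along rows or along columns. Integrating it and letting $R\to\infty$ gives
$$\iint n^+|\log\phi|=\iint n^-|\log\phi|+e_\phi\quad\text{in }[0,\infty],\qquad |e_\phi|\le1 .$$
For admissible profiles $e_\phi=1$ and $\iint m=1$. Substitute these identities into (3.1). Since $n(1-\log n)\le1$, no indeterminate expression arises. ∎

For real $\theta$ and $G>0$ we have
$$\sum_\pm n^\pm\Big(1+\log\frac{\gamma G}{n^\pm}\Big)\le2\gamma G\cosh\theta-\theta m, \tag{3.5}$$
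with equality exactly when $n^\pm=\gamma Ge^{\pm\theta}$. The inequality also holds for $G=0$. Taking $\theta=0$ shows that every profile satisfies $\mathcal E\le\gamma\iint\Sigma_{\beta/\gamma}+2$.

**Lemma 3.4.** *For $|\kappa|\le1$, the function $\Sigma_\kappa$ is concave in $(u,v)\in[-1,1]^2$. If it is affine on a segment, then either the segment lies in a side of the square, or $|\kappa|=1$ and it lies in the diagonal $u=-\kappa v$.*

*Proof.* Put $W=4G$, so that $2\Sigma_\kappa=W-\kappa uv-\kappa$. In the open square $W_{uu}<0$, and the Hessian determinant of $2\Sigma_\kappa$ equals $\big(1-(uv-\kappa W)^2\big)/W^2$. By Cauchy–Schwarz, $|uv|+W\le1$, with equality only if $|u|=|v|$. So the determinant is positive unless $|\kappa|=1$ and $u=-\kappa v$. ∎

### 3.3. Upper bounds

**Proposition 3.5.** *The energy is upper semicontinuous on each set $\{|P|\le K\}$, and*
$$\mathcal E(P)\le-|P|+e\gamma+|\beta|. \tag{3.6}$$
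*In regime (C), fix any labels on the left and bottom sides, and leave the rest of the configuration free. For a closed set $\mathcal A$ of profiles, the total weight of configurations with $P_N\in\mathcal A$ is at most $\exp N(\sup_{\mathcal A}\mathcal E+o(1))$, uniformly in the fixed labels.*

*Proof.* We first show that $\iint\phi\,st$ is continuous on $\{|P|\le K\}$ for continuous $\phi$. Cut the square into squares $B$ of side $1/M$. Let $s^B(y)$ be the average of $s$ over $x$ in $B$, and $t^B(x)$ the average of $t$ over $y$. Then $\iint_B|s-s^B|\le|m|(B)/M$, and likewise for $t$. Moreover $\iint_Bs^Bt^B=|B|\,\bar s_B\bar t_B$, where bars denote averages over $B$. So $\iint\phi\,st$ is a uniform limit of continuous functionals.

Hence, for continuous $\theta^\pm$, the functional
$$\mathcal E_\theta=\sum_\pm\Big[\int(\log\gamma-\theta^\pm)\,dn^\pm+\iint(e^{\theta^\pm}-\beta)A^\pm\Big]$$
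is continuous on $\{|P|\le K\}$. The variational formula for relative entropy gives $\mathcal E=\inf_\theta\mathcal E_\theta$. This proves semicontinuity, and $\theta^\pm=1+\log\gamma$ gives (3.6).

Now sample a configuration $\sigma$ vertex by vertex. At a vertex with inputs $00$, respectively $11$, make a corner with probability $e^{\theta^\pm}/(N+e^{\theta^\pm})$. Away from corners, $A^+$ and $A^-$ are the indicators of these two kinds of inputs. Using $1+x\le e^x$, we get
$$\text{weight}(\sigma)\le\operatorname{Prob}(\sigma)\exp N\big(\mathcal E_\theta(P_N)+o(1)\big),$$
uniformly over $|P_N|\le K$. With $\theta^\pm=1+\log\gamma_N$, the same computation bounds the total weight of $\{|P_N|>K\}$ by $\exp N(-K+e\gamma_N+|\beta_N|)$. Finally, cover the compact set $\mathcal A\cap\{|P|\le K\}$ by finitely many neighborhoods, choose a nearly optimal $\theta$ on each, and let $K\to\infty$. ∎

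In particular, $\mathcal E$ attains its maximum on admissible profiles.

*Upper bound in regime (D).* Fix a large $\Gamma$ and cut the grid into boxes of side $L=\lfloor\Gamma/c\rfloor$. This leaves $O(NL)$ vertices along the top and right sides. Each box is in regime (C) with parameters $(\Gamma,\kappa\Gamma)$.

Let $\bar s,\bar t$ be the averages of $s,t$ over a box. By (3.5), Lemma 3.4 and Jensen's inequality, its energy is at most $\Gamma\Sigma_\kappa(\bar s,\bar t)+2$. Cover $[0,1]^2$ by finitely many closed sets on which $\Sigma_\kappa$ varies by less than $1/(2\Gamma)$. Proposition 3.5 then gives, for large $N$ and any inputs of the box,
$$\sum_{\sigma}\text{weight}(\sigma)\,e^{-\Gamma L\Sigma_\kappa(\bar s,\bar t)}\le e^{3L}.$$
We multiply these estimates box by box. Each leftover vertex contributes at most $\max(1,b+c)\le e^{3c}$.

Let $\mathcal S_j(h)$ be defined like $\mathcal S(h)$, with $\nabla h$ replaced by its averages over dyadic squares of side $2^{-j}$. These functionals are continuous on $\mathfrak H$ and decrease to $\mathcal S$. By Jensen's inequality, the average of $\Sigma_\kappa(\bar s,\bar t)$ over the boxes is at most $\mathcal S_j(h_N)+o(1)$. Letting $N$, then $\Gamma$ and $j$, tend to infinity, we obtain for closed $\mathcal A\subset\mathfrak H$
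$$\limsup\frac1{cN^2}\log\text{weight}(h_N\in\mathcal A)\le\max_{\mathcal A}\mathcal S. \tag{3.7}$$

### 3.4. Maximizers via Euler–Lagrange equations

**Theorem 3.6.** *Let $P$ be an admissible maximizer of $\mathcal E$, for any $\gamma>0$ and $\beta\in\mathbb R$. There are bounded non-negative functions $p^\pm,q^\pm$ on $\Omega$, with $p^+,q^+$ bounded away from zero, such that*
$$n^\pm=\tfrac\gamma4\,p^\pm q^\pm,\qquad p^+p^-=1-u^2,\qquad q^+q^-=1-v^2 .$$
*The functions $u,p^\pm$ are uniformly Lipschitz in $x$, the functions $v,q^\pm$ are uniformly Lipschitz in $y$, and*
$$u_x=v_y=-\tfrac\gamma2(p^+q^+-p^-q^-),\qquad p^\pm_x=\mp(\gamma uq^\mp+\beta vp^\pm),\qquad q^\pm_y=\mp(\gamma vp^\mp+\beta uq^\pm). \tag{3.8}$$

If one formally sets $n^-=0$, these equations give $(\log n^+)_{xy}=4\beta n^+$, the Liouville equation of [GK].

*Proof.* **Step 1.** Optimizing (3.4) pointwise with $m$ fixed gives $n^+n^-=\gamma^2G^2$ a.e. on $\Omega$.

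**Step 2: $n^+$ is bounded away from zero on $\Omega$.** Let $g\ge 0$ be a bounded function giving each cell the same mass as $g_0$. Its marginals $g_1(x),g_2(y)$ need not be uniform. For $0<\varepsilon<1/2$ put
$$n^+_\varepsilon=(1-\varepsilon)n^++\varepsilon g,\qquad n^-_\varepsilon=(1-\varepsilon)n^-,\qquad j_i=1-\varepsilon+\varepsilon g_i .$$
The change of variables $(x,y)\mapsto(\int_0^xj_1,\int_0^yj_2)$ preserves each cell. It pushes $n_\varepsilon^\pm$ forward to an admissible profile $P_\varepsilon$, with densities $n^\pm_\varepsilon/(j_1j_2)$. In the old coordinates,
$$j_2s_\varepsilon=(1-\varepsilon)s+\varepsilon\int_0^xg,\qquad j_2(1-s_\varepsilon)=(1-\varepsilon)(1-s)+\varepsilon\int_x^1g,$$
and similarly for $t_\varepsilon$. Hence $G_\varepsilon^2\ge(1-\varepsilon)^4G^2/(j_1j_2)^2$. Also $\iint A$ changes by $O(\varepsilon)$, uniformly in $g$.

Insert this into (3.3). The terms containing $\log(j_1j_2)$ add up to
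$$\iint(n^+_\varepsilon-n^-_\varepsilon)\log(j_1j_2)=\int j_1\log j_1+\int j_2\log j_2\ge0 .$$
With $\mathrm{ent}(n)=n(1-\log n)$, we conclude that
$$0\ge\mathcal E(P_\varepsilon)-\mathcal E(P)\ge\iint\big[\mathrm{ent}(n^+_\varepsilon)-\mathrm{ent}(n^+)\big]-C\varepsilon,$$
where $C$ does not depend on $g$. Divide by $\varepsilon$ and let $\varepsilon\downarrow0$. By concavity and monotone convergence, $\iint g\log n^+\ge-C'$.

Now concentrate $g$, in each cell, where $n^+$ is close to its essential infimum on that cell. All these infima are finite, so the inequality forces each to be positive. Thus $n^+\ge\eta_0>0$ on $\Omega$.

**Step 3.** By Steps 1 and 2, $n^-\le CG^2$. Let a row meet $\Omega$ in $[x_-,x_+]$. There $s_x\ge\eta_0-Cs(1-s)$, with $s(x_-)=0$ and $s(x_+)=1$. Therefore
$$s(1-s)\ge\eta_1\min(x-x_-,\,x_+-x) \tag{3.9}$$
for some $\eta_1>0$. The same holds for $t$ along columns.

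Let $\phi$ be bounded, supported in $\Omega$, and with zero marginals. By (3.9), $|\int_0^x\phi|\le Cs(1-s)$ and $|\int_0^y\phi|\le Ct(1-t)$. So $(n^++\varepsilon\phi,n^-)$ is admissible for small $\varepsilon$ of either sign, and we can differentiate (3.3) under the integral. Define the bounded functions
$$\Lambda_1=-\int_0^x\Big(\frac{4un^-}{1-u^2}+\beta v\Big)dx',\qquad\Lambda_2=-\int_0^y\Big(\frac{4vn^-}{1-v^2}+\beta u\Big)dy',$$
where the fractions are zero off $\Omega$. After an integration by parts, the vanishing of the derivative reads
$$\iint\phi\,(\Lambda_1+\Lambda_2-\log n^+)=0 .$$

The functions $\alpha_1(x)+\alpha_2(y)$ form a closed subspace of $L^1(\Omega)$. Indeed, averaging inside a cell controls each $\alpha_i$ modulo its means over the grid intervals, and those means span a finite-dimensional space. By the Hahn–Banach theorem,
$$\log n^+=\Lambda_1+\Lambda_2+\alpha_1(x)+\alpha_2(y)\quad\text{on }\Omega .$$
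The integrals of $n^+=m+n^-$ along rows and columns are bounded, so $\alpha_1,\alpha_2$ are bounded above. Since $n^+\ge\eta_0$, they are also bounded below.

Set $p^+=2\gamma^{-1/2}e^{\Lambda_1+\alpha_2}$ and $q^+=2\gamma^{-1/2}e^{\Lambda_2+\alpha_1}$, and then $p^-=(1-u^2)/p^+$ and $q^-=(1-v^2)/q^+$. Step 1 gives $n^\pm=\frac\gamma4p^\pm q^\pm$. The equations for $u,v,p^+,q^+$ follow from the definitions. Those for $p^-,q^-$ follow by differentiating $p^+p^-=1-u^2$ and $q^+q^-=1-v^2$. ∎

For $z\in\mathbb C\setminus\{0\}$ put
$$k=\beta+\gamma z,\qquad\ell=\beta+\gamma/z,\qquad\omega=k+\ell,$$
$$U=\frac12\begin{pmatrix}kv&\gamma q^+\\ z\omega q^-&-kv\end{pmatrix},\qquad V=\frac12\begin{pmatrix}-\ell u&\gamma p^-/z\\ \omega p^+&\ell u\end{pmatrix}.$$

**Proposition 3.7** (Lax pair). *The equations (3.8) imply $U_y-V_x+[U,V]=0$ for every $z$.*

*Proof.* The matrix is traceless. Its $(1,1)$, $(1,2)$ and $(2,1)$ entries are, respectively,
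$$\tfrac12(kv_y+\ell u_x)+\tfrac{\gamma\omega}4(p^+q^+-p^-q^-),$$
$$\tfrac\gamma2\big(q^+_y-p^-_x/z+kvp^-/z+\ell uq^+\big),\qquad\tfrac\omega2\big(zq^-_y-p^+_x-z\ell uq^--kvp^+\big).$$
Each vanishes by (3.8). ∎

### 3.5. Lower bounds and uniqueness

Take $h\in\mathfrak H$. Cut the grid into rectangular blocks, each contained in a cell, and assign the integer $\lfloor Nh\rfloor$ to each block corner. For a block of width $L_1$ and height $L_2$, let $S_0,S_1,T_0,T_1$ be the increments of these integers along its left, right, bottom and top sides. Then $0\le S_i\le L_2$ and $0\le T_i\le L_1$. Put $\nu=S_1-S_0=T_1-T_0$ and $\lambda=cL_1L_2$. For each block choose an integer $n$ with
$$\max(0,-\nu)\le n\le\min(S_0,\,T_0,\,L_2-S_1,\,L_1-T_1).$$
The choice $n=\max(0,-\nu)$ is always possible. Off $\Omega$ we have $\nu=0$ and take $n=0$.

**Lemma 3.8.** *With $(x)_n$ the falling factorial,*
$$Z_N\ge e^{-2N}\prod_{\rm blocks}\frac{\lambda^{n+\nu}}{(n+\nu)!}\,\frac{\lambda^n}{n!}\,\frac{(S_0)_n(L_2-S_1)_n(T_0)_n(L_1-T_1)_n}{(L_1L_2)^{2n}}\;b^{\,D}, \tag{3.10}$$
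*where $D=S_0T_0+(L_2-S_0)(L_1-T_0)+O\big((2n+\nu)(L_1+L_2)\big)$.*

*Proof.* Fill the blocks in order. Inductively, $S_0$ rows and $T_0$ columns enter a block with label $1$. Match $n$ of these rows with $n$ of these columns, and place negative corners at the crossings. Match $n+\nu$ rows of label $0$ with $n+\nu$ columns of label $0$, and place positive corners. No line gets two corners in the block, so each choice is valid, and the final configuration satisfies DWBC. The number of choices in the block is
$$\frac{(S_0)_n(T_0)_n}{n!}\cdot\frac{(L_2-S_0)_{n+\nu}(L_1-T_0)_{n+\nu}}{(n+\nu)!}.$$
Write $(L_2-S_0)_{n+\nu}=(L_2-S_1)_n\,(L_2-S_0)!/(L_2-S_1)!$. Along a row of blocks the ratios of factorials multiply to $L_2!\ge e^{-L_2}\prod L_2^{\nu}$, because the numbers $\nu$ in that row add up to $L_2$. Columns are treated in the same way. Finally, the block has $2n+\nu$ corners, and each changes the number of $b$-vertices by $O(L_1+L_2)$. ∎

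*Proof of Theorem 3.1.* Apply Lemma 3.8 to the height function of a maximizer, with $M^2$ nearly equal blocks. Here $M$ is a multiple of the denominator of $\Omega$. Fix a small $\eta>0$.

In a block $B\subset\Omega$ at distance at least $\eta$ from the ends of its rows and columns, take $n=\lfloor N\iint_Bn^-\rfloor$. This is allowed for large $M$ and $N$, by (3.9), since $n=O(N/M^2)$ and $n^+\ge\eta_0$. In the other blocks of $\Omega$ we have $G^2=O(\eta+1/M)$. So $m\ge\eta_0/2$ there, and we take $n=0$.

By Stirling's formula, $N^{-1}$ times the logarithm of (3.10) has lower limit at least
$$-2+\sum_B|B|\Big[\bar n^+\Big(1+\log\frac\gamma{\bar n^+}\Big)+\bar n^-\Big(1+\log\frac{\gamma\bar G^2}{\bar n^-}\Big)-\beta\bar A\Big]-O_\eta(1/M).$$
Here $\bar n^\pm$ are the chosen corner densities, and $\bar G,\bar A$ are computed from the averages of $s,t$ on the sides of $B$. Let $M\to\infty$ and then $\eta\to0$. By Lebesgue differentiation and bounded convergence, this expression tends to (3.3). So $\liminf N^{-1}\log Z_N\ge\mathcal F$. Together with Proposition 3.5, this gives the limit and the concentration.

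Now let $|\beta|\le\gamma$, and let $P_0,P_1$ be maximizers. Both have $G>0$ a.e. on $\Omega$. By (3.5), once $n^\pm$ are optimized for given $m$, the integrand of (3.4) is $\min_\theta\mathcal L_\theta$, where
$$\mathcal L_\theta=\gamma\cosh\theta\;\Sigma_{\beta/(\gamma\cosh\theta)}(u,v)-\theta m .$$
By Lemma 3.4, $\mathcal L_\theta$ is concave in $(u,v,m)$. At each point of $\Omega$, let $\theta$ be optimal for the midpoint of $P_0$ and $P_1$. Then
$$\mathcal L_\theta(\text{midpoint})\ge\tfrac12\sum_i\mathcal L_\theta(P_i)\ge\tfrac12\sum_i\min_{\theta'}\mathcal L_{\theta'}(P_i),$$
and maximality forces equality a.e. So $\theta$ is optimal for both profiles, that is, $m_i=2\gamma G_i\sinh\theta$. Where $\theta=0$, this gives $m_0=m_1=0$. Where $\theta\ne0$, strict concavity in $(u,v)$ gives $G_0=G_1$, and again $m_0=m_1$. Since $m$ determines a maximizer, $P_0=P_1$. ∎

*Proof of Theorem 3.2.* Fix $h\in\mathfrak H$ and $0<\varepsilon<\eta$. Use blocks with sides $(1+o(1))\varepsilon/c$. These sides tend to infinity and are $o(N)$, and $\lambda\sim\varepsilon L_i$.

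Call a block *good* if all four ratios $S_i/L_2$, $T_i/L_1$ lie in $[\eta,1-\eta]$. In a good block take $n=\max(\lfloor\lambda\bar G\rfloor,-\nu)$, where $\bar G$ is the value of $G$ at $(S_0/L_2,T_0/L_1)$. In the other blocks take $n=\max(0,-\nu)$. Let $\Pi$ be the factor of a block in (3.10). The bounds $\lambda^j/j!\ge(\lambda/j)^j$ and $(x)_n\ge n!\ge(n/e)^n$ show that $\lambda^{-1}\log\Pi\ge-C_\varepsilon$ for all blocks.

At a point where $h$ is differentiable, the block containing it has $S_i/L_2\to s$, $T_i/L_1\to t$ and $\nu=o(\lambda)$. If the block is good, Stirling's formula gives
$$\lambda^{-1}\log\Pi\ge2G-\kappa A-O(\varepsilon/\eta)-o(1).$$
Otherwise $n=o(\lambda)$ and $G\le\sqrt\eta$, and the same bounds give $\lambda^{-1}\log\Pi\ge-\kappa A-o(1)$. The numbers $\lambda$ add up to $cN^2$, and $N=o(cN^2)$. Apply Fatou's lemma, then let $\varepsilon\to0$ and $\eta\to0$. We get
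$$\liminf\,(cN^2)^{-1}\log Z_N\ge\mathcal S(h).$$

By (3.7) and the upper semicontinuity of $\mathcal S$, only uniqueness remains. The inward derivative of $\Sigma_\kappa$ is $+\infty$ in the relative interior of each side of $[-1,1]^2$. Mixing a maximizer with $h_0$ therefore shows that its $(u,v)$ lies in such an open side only on a null set.

Given two maximizers, their midpoint is a third one, and $\Sigma_\kappa$ is a.e. affine between their gradients. By Lemma 3.4, the gradients agree a.e. if $|\kappa|<1$. If $|\kappa|=1$, the difference of the two maximizers is constant along a fixed diagonal direction. It vanishes on the boundary, so it is zero. ∎

## 4. Solution for domain wall boundary conditions

### 4.1. The formula

From now on $\Omega=[0,1]^2$. The function $\omega(z)=2\beta+\gamma(z+1/z)$ is real on the unit circle. Define $d_n$ and $\chi$ by
$$\log\frac{1-e^{-\omega(z)}}{\omega(z)}=\sum_{n\in\mathbb Z}d_nz^n\quad(|z|=1),\qquad\chi(z)=\exp\Big(\frac{d_0}2+\sum_{n\ge1}d_nz^n\Big)\quad(|z|\le1).$$
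For $\zeta\in\mathbb C$ and $i,j\ge0$ put
$$\mathsf H_\zeta(x,y)_{ij}=\frac1{2\pi\mathrm i}\oint\frac{e^{\gamma(xz-y/z)}}{(z-\zeta)\,\chi(1/z)}\,\frac{dz}{z^{i+j+1}},$$
where the contour is a circle of radius greater than $\max(1,|\zeta|)$. These entries decay faster than any exponential in $i+j$, so we can define
$$\tau_\zeta(x,y)=\det\Big(1+\frac\zeta\gamma\,\mathsf H_\zeta(y,x)\,\mathsf H_\zeta(x,y)\Big)_{\ell^2(\mathbb Z_{\ge0})}.$$
Let $\delta=\sqrt{\beta^2-\gamma^2}$, which may be imaginary. The zeros of $\omega$ are $z_\pm=(-\beta\pm\delta)/\gamma$.

**Theorem 4.1.** *For every $\gamma>0$ and $\beta\in\mathbb R$, the maximizer of $\mathcal E$ is unique. Its height function, which is the limit shape in regime (C), is*
$$\mathfrak h_{\gamma,\beta}(x,y)=\frac1{2\delta}\log\frac{\tau_{z_+}(x,y)}{\tau_{z_-}(x,y)}, \tag{4.1}$$
*with the continuous branch vanishing at the origin. For $\delta=0$ the right side means $\gamma^{-1}\partial_\zeta\log\tau_\zeta$ at $\zeta=-\beta/\gamma$. Moreover,*
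$$\mathcal F=\log\gamma-1+\int_0^1d_0(\varepsilon\gamma,\varepsilon\beta)\,d\varepsilon. \tag{4.2}$$

**Remark 4.2.** Let $\gamma\to0$ with $r=2\beta>0$ fixed. Then $\tau_{z_+}\to1$, and only the $(0,0)$ entries contribute to $\tau_{z_-}$. The formula becomes
$$-\frac1r\log\Big(1-\frac{(1-e^{-rx})(1-e^{-ry})}{1-e^{-r}}\Big),$$
which is the Mallows permuton of [St].

The proof has three parts. We derive a factorization identity for the boundary values of a maximizer, show that the factors have no zeros in the unit disc, and then reconstruct the interior.

### 4.2. Boundary values

Fix a maximizer. Let $X(x,y)$ solve $X_x=UX$ with $X(0,y)=1$, and let $Y(x,y)$ solve $Y_y=VY$ with $Y(x,0)=1$. The matrix $U$ is Lipschitz in $y$, and $V$ is Lipschitz in $x$. So Duhamel's formula and Proposition 3.7 give $X_y=VX-XV(0,y)$. Consequently,
$$\Psi:=Y(x,y)\,X(x,0)=X(x,y)\,Y(0,y). \tag{4.3}$$

On the bottom and top sides, $q^-=0$ and $v=1,-1$ respectively. On the left and right sides, $p^-=0$ and $u=1,-1$ respectively. Put
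$$\rho_1(x)=\tfrac{\sqrt\gamma}2e^{-\beta x}q^+(x,0),\qquad\rho_2(y)=\tfrac{\sqrt\gamma}2e^{-\beta y}p^+(0,y),\qquad\varphi_i(z)=\int_0^1\rho_i(x)e^{-\gamma zx}dx .$$
Solving the triangular systems, we find
$$X(x,0)=\begin{pmatrix}e^{kx/2}&e^{kx/2}\mathcal B\\0&e^{-kx/2}\end{pmatrix},\qquad Y(0,y)=\begin{pmatrix}e^{-\ell y/2}&0\\e^{\ell y/2}\mathcal C&e^{\ell y/2}\end{pmatrix},$$
where
$$\mathcal B=\sqrt\gamma\int_0^x\rho_1(x')e^{-\gamma zx'}dx',\qquad\mathcal C=\frac\omega{\sqrt\gamma}\int_0^y\rho_2(y')e^{-\gamma y'/z}dy' .$$
Similarly, $Y(1,y)$ is lower triangular with $Y_{11}=e^{\ell y/2}$, and $X(1,1)$ is upper triangular with $X_{11}=e^{-k/2}$. The $(1,2)$ entry of (4.3) at $x=1$ gives
$$X_{12}(1,y)=\sqrt\gamma\,e^{k/2}\varphi_1(z)\quad\text{for all }y. \tag{4.4}$$
The $(1,1)$ entry at $x=y=1$ then gives
$$\varphi_1(z)\,\varphi_2(1/z)=\frac{1-e^{-\omega(z)}}{\omega(z)}. \tag{4.5}$$

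### 4.3. Locating the zeros

Equation (4.5) does not say how the zeros of its right side are shared between the two factors. We settle this by computing the energy. Let $\mathcal D(P)=|P|-\beta\iint A$, and let
$$J(P)=\sum_i\log\frac1{|z_i|},$$
where $z_i$ runs over the zeros of $\varphi_1$ and of $\varphi_2$ in the unit disc, with multiplicity.

**Lemma 4.3.** *Every maximizer satisfies $\mathcal E+\mathcal D=\log\gamma+d_0-J$.*

*Proof.* At $z=0$, equations (3.8) show that $f=2s/p^+$ solves the Riccati equation
$$f_x=\tfrac\gamma2q^++\beta vf-\tfrac\gamma2q^-f^2,\qquad f(0,y)=0 .$$
Hence $f=X_{12}/X_{22}$, and $(\log X_{22})_x=\frac\gamma2q^-f-\frac\beta2v=\frac{n^-}{1-s}-\frac\beta2v$. So for a.e. $y$,
$$\log X_{12}(1,y)=\log\frac2{p^+(1,y)}+\int_0^1\Big(\frac{n^-}{1-s}-\frac\beta2v\Big)dx .$$
On the other hand, integration by parts gives
$$\int_0^1m\log p^+\,dx=\log p^+(1,y)+\int_0^1\Big(\frac{un^-}{1-s}+\beta sv\Big)dx .$$
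The sum of the two right sides is $\log2+\int_0^1(2n^--\frac\beta2uv)\,dx$. Integrate over $y$, and use (4.4) and $|P|=1+2\iint n^-$. This yields
$$\iint m\log\frac{\sqrt\gamma\,p^+}2=\mathcal D-1-\log\varphi_1(0).$$
By symmetry the same holds for $q^+$ and $\varphi_2$.

Since $n^+n^-=\gamma^2G^2$, formula (3.3) reads $\mathcal E=\log\gamma-2+\mathcal D-\iint m\log n^+$. Hence $\mathcal E+\mathcal D=\log\gamma+\log\big(\varphi_1(0)\varphi_2(0)\big)$. Jensen's formula applied to (4.5) gives $\log\big(\varphi_1(0)\varphi_2(0)\big)=d_0-J$. ∎

**Proposition 4.4.** *Every maximizer has $J=0$, and (4.2) holds.*

*Proof.* Consider the parameters $(\varepsilon\gamma,\varepsilon\beta)$ for $0<\varepsilon\le1$, and mark the corresponding quantities by a subscript $\varepsilon$.

Suppose first that $\varepsilon\gamma<\pi$. Since $\rho_i>0$, the function $e^{\varepsilon\gamma z/2}\varphi_i(z)$ has positive real part on the unit disc. So $J=0$.

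Next, by (4.5), any zero $z_i$ satisfies $\omega(z_i)\in2\pi\mathrm i\mathbb Z\setminus\{0\}$. This forces $|z_i|^{-1}-|z_i|\ge2\pi/\gamma$. So for all $\varepsilon\le1$ we have a gap:
$$J=0\quad\text{or}\quad J\ge\operatorname{arcsinh}(\pi/\gamma).$$

Fix $\varepsilon_0<\min(1,\pi/\gamma)$. Let $P,P'$ be maximizers for $\varepsilon<\varepsilon'$ in $[\varepsilon_0,1]$. Their masses are uniformly bounded, by (3.6). Maximality gives
$$\mathcal E_{\varepsilon'}(P)-\mathcal E_\varepsilon(P)\le\mathcal F_{\varepsilon'}-\mathcal F_\varepsilon\le\mathcal E_{\varepsilon'}(P')-\mathcal E_\varepsilon(P').$$
By (3.1), the left side is $\log(\varepsilon'/\varepsilon)\,[\mathcal D_\varepsilon(P)+O(\varepsilon'-\varepsilon)]$. The right side is the same expression with $\mathcal D_{\varepsilon'}(P')$. Thus $\mathcal F_\varepsilon$ is Lipschitz on $[\varepsilon_0,1]$, and $\mathcal D_{\varepsilon'}(P')\ge\mathcal D_\varepsilon(P)-C(\varepsilon'-\varepsilon)$. Lemma 4.3 now yields
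$$J(P')\le J(P)+C'(\varepsilon'-\varepsilon).$$
Move from $\varepsilon_0$ to $1$ in small steps. Because of the gap, every maximizer has $J=0$ at every step.

The same inequalities give $\varepsilon\,d\mathcal F_\varepsilon/d\varepsilon=\mathcal D_\varepsilon$ a.e. So, by Lemma 4.3,
$$\frac d{d\varepsilon}(\varepsilon\mathcal F_\varepsilon)=\log(\varepsilon\gamma)+d_0(\varepsilon\gamma,\varepsilon\beta).$$
Comparison with the profile $n^+=1$, $n^-=0$, together with (3.6), shows that $\varepsilon\mathcal F_\varepsilon\to0$ as $\varepsilon\to0$. Integrating gives (4.2). ∎

So $\varphi_1,\varphi_2$ have no zeros in the closed disc, and (4.5) is a Wiener–Hopf factorization. We may replace $p^\pm,q^\pm$ by $\mu^{\pm1}p^\pm,\mu^{\mp1}q^\pm$ for any $\mu>0$ without affecting Theorem 3.6. After doing so we have $\varphi_1=\varphi_2=\chi$ and $\rho_1=\rho_2=:\rho$.

### 4.4. Reconstruction of the height function

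*Proof of Theorem 4.1.* In this proof, $O(z^{-j})$ denotes $z^{-j}$ times a function holomorphic at $z=\infty$. Fix $(x,y)$ and put $\vartheta=kx-\ell y$.

**Step 1: the symbols.** Let $R(z)=1/(\omega(z)\chi(1/z))=O(z^{-1})$. This function is the Laplace transform $\int_0^\infty\rho_*(x)e^{-\gamma zx}dx$ of an entire function $\rho_*$ of exponential type. By (4.5), $\chi=R+e^{-\gamma z}O(z^{-1})$. The last term is the transform of a function supported in $[1,\infty)$, so $\rho=\rho_*$ on $[0,1]$. Therefore
$$\int_0^x\rho(x')e^{\gamma z(x-x')}dx'=R(z)e^{\gamma zx}+O(z^{-1}).$$
Define
$$\mathsf a(z)=\frac{e^{\gamma(xz-y/z)}}{\omega(z)\chi(1/z)}=\sum_n a_nz^n\quad\text{for large }|z|,\qquad\mathsf b(z)=\frac{e^{\gamma(y/z-xz)}}{\chi(z)}=\sum_n b_nz^{-n}\quad\text{for small }|z|,$$
and put $\varkappa=\sqrt\gamma\,e^{\beta(x-y)}$. It follows that $e^\vartheta\mathcal B-\varkappa\,\mathsf a=O(z^{-1})$, and that $e^{-\vartheta}\mathcal C-\varkappa^{-1}\mathsf b$ is holomorphic at $z=0$.

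**Step 2: a linear system.** The matrix $X$ is entire in $z$. Conjugation by $\operatorname{diag}(1,z)$ makes $V$ a polynomial in $1/z$, whose constant term is real with non-negative off-diagonal entries. So $Y_{11},Y_{22},zY_{12},Y_{21}/z$ are entire in $1/z$, and $Y_{11}(\infty)>0$. By (4.3),
$$F:=\Psi_{11}e^{-\vartheta/2}=Y_{11}e^{\ell y/2}=\sum_{j\ge0}F_jz^{-j},\qquad Q:=\Psi_{12}e^{\vartheta/2}=X_{12}e^{kx/2}=\sum_{i\ge0}Q_iz^i,$$
with $F_0>0$. Also by (4.3), $Q-e^\vartheta\mathcal BF=Y_{12}e^{-\ell y/2}$ and $F-e^{-\vartheta}\mathcal CQ=X_{11}e^{-kx/2}$. Hence
$$Q-e^\vartheta\mathcal BF=O(z^{-1}),\qquad F-e^{-\vartheta}\mathcal CQ\ \text{ is entire}. \tag{4.6}$$
Comparing coefficients and eliminating $Q$, we get
$$F_j=\sum_{l\ge0}K_{jl}F_l\quad(j\ge1),\qquad K_{jl}=\sum_{i\ge0}b_{j+i}\,a_{i+l}.$$
Let $\mathsf K=(K_{jl})_{j,l\ge1}$. Its entries decay faster than any exponential.

**Step 3: $1-\mathsf K$ is invertible.** A vector in its kernel gives a pair $\tilde F,\tilde Q$, entire in $1/z$ and in $z$ respectively, that satisfies (4.6) with $\tilde F(\infty)=0$. Consider the row vector $\psi=(\tilde Fe^{\vartheta/2},\tilde Qe^{-\vartheta/2})$. By (4.6), $\psi\,Y(0,y)^{-1}$ is entire, and $\psi\,X(x,0)^{-1}=O(z^{-1})$.

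The two factorizations in (4.3) then show that $\psi\Psi^{-1}$ is entire, with components $O(1)$ and $O(z^{-1})$. By Liouville's theorem, $\psi$ is a constant multiple of the first row of $\Psi$. So $\tilde F$ is a multiple of $F$, and $F_0>0$ forces $\tilde F=0$.

**Step 4: determinants.** For $|w|>1$, let $\mathsf e=(w^{-j})_{j\ge1}$ and $\mathsf k=(K_{j0})_{j\ge1}$. Then
$$\frac{F(w)}{F_0}=1+\mathsf e^{T}(1-\mathsf K)^{-1}\mathsf k=\frac{\det(1-\mathsf K+\mathsf k\mathsf e^T)}{\det(1-\mathsf K)} .$$
Let $\mathsf L_{jl}=\mathbf 1_{j=l}-w^{-1}\mathbf 1_{j+1=l}$. The operator $\mathsf K^w=\mathsf L^{-1}(\mathsf K-\mathsf k\mathsf e^T)\mathsf L$ has the same form as $\mathsf K$, with $a_n$ and $b_n$ replaced by
$$a_n-a_{n-1}/w\qquad\text{and}\qquad\sum_{j\ge0}b_{n+j}w^{-j}.$$
These are the coefficients of $\mathsf a(z)(1-z/w)$ and of $\mathsf b(z)/(1-z/w)$. By analytic continuation,
$$F(w)/F_0=\det(1-\mathsf K^w)/\det(1-\mathsf K)\qquad\text{for all }w\ne0 .$$
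For $\zeta=z_\pm$ we have $z\omega=\gamma(z-\zeta)(z-1/\zeta)$. Substituting this into the two symbols gives
$$\mathsf K^{1/\zeta}=-\frac\zeta\gamma\,\mathsf H_\zeta(y,x)\,\mathsf H_\zeta(x,y).$$
Since $z_+z_-=1$, we obtain $F(z_\mp)=F_0\,\tau_{z_\pm}/\det(1-\mathsf K)$.

**Step 5: the height function.** At $z=z_\pm$ we have $\omega=0$ and $k=-\ell=\pm\delta$, so $U$ and $V$ are upper triangular. Since $v\,dx+u\,dy=d(x+y-2h)$, we find
$$\Psi_{11}=e^{\pm\delta(x+y-2h)/2},\qquad\text{that is,}\qquad F(z_\pm)=e^{\mp\delta h}.$$
Thus $\tau_{z_\pm}\ne0$, and $e^{2\delta h}=\tau_{z_+}/\tau_{z_-}$. For $\delta\ne0$ this determines $h$, and hence the maximizer.

For $\delta=0$, uniqueness is part of Theorem 3.1. By compactness and upper semicontinuity, the unique maximizer depends continuously on $\beta$. So the formula follows by letting $\delta\to0$. ∎

## 5. The disordered side: an ellipse

We now solve the variational problem of Theorem 3.2 for DWBC. Let
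$$\Phi(\xi)=\frac2\pi\int_{-1}^\xi\sqrt{1-\sigma^2}\,d\sigma$$
be the distribution function of the semicircle law.

**Theorem 5.1.** *Let $|\kappa|<1$, and let $(\xi_1,\xi_2)$ be a uniform random point of the ellipse*
$$\xi_1^2-2\kappa\xi_1\xi_2+\xi_2^2\le1-\kappa^2 .$$
*In regime (D), the limit shape for DWBC is*
$$\mathfrak h^\infty_\kappa(x,y)=\operatorname{Prob}\big(\Phi(\xi_1)\le x,\ \Phi(\xi_2)\le y\big).$$
*For $\kappa=1$ it is $\min(x,y)$, and for $\kappa=-1$ it is $\max(0,x+y-1)$.*

*Proof.* If $|\kappa|=1$, then $\Sigma_\kappa$ is maximal on the diagonal $u=-\kappa v$, and the stated functions have their gradients there.

Let $|\kappa|<1$ and $\mu=\sqrt{1-\kappa^2}$. Given $\xi_2$, the variable $\xi_1$ is uniform on the interval with endpoints $\kappa\xi_2\pm\mu\sqrt{1-\xi_2^2}$. Both marginals are therefore semicircular, and $\mathfrak h_\kappa^\infty\in\mathfrak H$. In the coordinates $x=\Phi(\xi_1)$, $y=\Phi(\xi_2)$, its gradient is given by
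$$u=-\frac{\xi_1-\kappa\xi_2}{\mu\sqrt{1-\xi_2^2}},\qquad v=-\frac{\xi_2-\kappa\xi_1}{\mu\sqrt{1-\xi_1^2}},$$
each truncated to $[-1,1]$. Outside the ellipse, $|u|=|v|=1$. Inside it, $(1-v^2)/(1-u^2)=(1-\xi_2^2)/(1-\xi_1^2)$, and hence
$$2\,\partial_u\Sigma_\kappa=-u\sqrt{\frac{1-v^2}{1-u^2}}-\kappa v=\frac{\mu\,\xi_1}{\sqrt{1-\xi_1^2}}=:\alpha(x).$$
Likewise $2\,\partial_v\Sigma_\kappa=\alpha(y)$. The function $\alpha$ is increasing and integrable on $(0,1)$.

We claim that at every point of the open square, and for all $(\tilde u,\tilde v)\in[-1,1]^2$,
$$2\Sigma_\kappa(\tilde u,\tilde v)-2\Sigma_\kappa(u,v)\le\alpha(x)(\tilde u-u)+\alpha(y)(\tilde v-v). \tag{5.1}$$
Inside the ellipse this is concavity, and on its boundary it follows by continuity. From an outside point, move horizontally to the nearest point $(x',y)$ of the ellipse. Along the way $(u,v)$ is continuous with values in $\{\pm1\}^2$, so it is constant. Moreover $x<x'$ if $u=1$, and $x>x'$ if $u=-1$. In both cases $(\alpha(x)-\alpha(x'))(\tilde u-u)\ge0$. So (5.1) at $(x',y)$ implies (5.1) at $(x,y)$.

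Apply (5.1) to the gradient of any $\tilde h\in\mathfrak H$ and integrate. The boundary conditions give $\int(\tilde u-u)\,dy=0$ for each $x$, and $\int(\tilde v-v)\,dx=0$ for each $y$. So the right side integrates to zero, and $\mathfrak h^\infty_\kappa$ maximizes $\mathcal S$. Theorem 3.2 completes the proof. ∎

**Remark 5.2.** The limit shape is affine in four regions, bounded by the image of the ellipse under $(\Phi,\Phi)$. For $\kappa=0$, the arc nearest the origin is
$$x+y=\frac12-\frac1\pi\cos\pi(x-y).$$
This agrees with the $\Delta\to1$ limit of the arctic curve predicted by Colomo and Pronko [CP].

**Corollary 5.3.** *If $\gamma\to\infty$ and $\beta/\gamma\to\kappa\in[-1,1]$, then $\mathfrak h_{\gamma,\beta}\to\mathfrak h_\kappa^\infty$ uniformly. For DWBC and any sequence of weights with $c\to0$, $\liminf Nc>0$ and $\Delta\le1$,*
$$\sup_{x,y}\big|h_N(x,y)-\mathfrak h_{\gamma_N,\beta_N}(x,y)\big|\to0\quad\text{in probability}.$$

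*Proof.* Take parameters $(\gamma_j,\beta_j)$ as in the first claim. By Theorems 3.1 and 4.1, we can choose $N_j\ge j\gamma_j$ such that, with these parameters, $h_{N_j}$ is within $1/j$ of $\mathfrak h_{\gamma_j,\beta_j}$ with probability at least $1/2$. This sequence of models is in regime (D), so Theorem 5.1 gives the first claim.

For the second claim, pass to a subsequence in regime (C) or (D). In regime (C), use Theorem 4.1 and the continuity of the maximizer in $(\gamma,\beta)$. In regime (D), use Theorem 5.1 and the first claim. ∎
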